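\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry,framed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bz}{\mathbf z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\title{The Communication Complexity of Monotone Inclusions\\ on Ring Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much $n$ agents on a ring must communicate to find a zero of the sum of their strongly monotone operators on $\R^d$. The lower bounds hold for arbitrary randomised protocols, with unlimited local computation and no assumption on the form of the messages. Let $\kappa$ be the condition number and $\eps$ the accuracy. Put $M=\sqrt\kappa\log(1/\eps)$ for cocoercive operators and $M=\kappa\log(1/\eps)$ for Lipschitz continuous ones. If $d$ exceeds a fixed polynomial in $M$, then every protocol transmits $\Omega(ndM)$ bits, and it takes $\Omega(nM)$ rounds unless its messages have length nearly quadratic in $d$. A quantised splitting method attains the first bound up to a factor $\log n$ and the second up to a constant. In particular, minimising the sum of two smooth strongly convex functions held by two parties costs $\Theta(d\sqrt\kappa\log(1/\eps))$ bits.
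\end{abstract}

\section{Introduction}
This paper is about the communication needed to solve a monotone inclusion whose operators are held by different agents. The problem is to
\begin{equation}\label{eq:problem}
\text{find }x\in\R^d\text{ such that }0\in\sum_{i=1}^n(A_i+B_i)(x),
\end{equation}
where each $A_i$ is maximally monotone, and each $B_i$ is $\frac1L$-cocoercive, or merely monotone and $L$-Lipschitz. The agents form a ring, and only Agent $i$ knows $A_i$ and $B_i$. We take the $B_i$ to be $\mu$-strongly monotone and measure difficulty by $\kappa:=L/\mu$. Our lower bounds hold already for $A_i=0$ and affine $B_i$, so they apply to both of the following examples.

\begin{example}[Minimisation]
If $f_1,\dots,f_n$ are $\mu$-strongly convex with $L$-Lipschitz gradients, then minimising $\sum_if_i$ is \eqref{eq:problem} with $A_i=0$ and the cocoercive operators $B_i=\nabla f_i$.
\end{example}

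\begin{example}[Saddle points]\label{ex:saddle}
If $\Phi_1,\dots,\Phi_n$ are smooth and strongly convex-concave, then finding a saddle point of $\sum_i\Phi_i$ is \eqref{eq:problem} with $A_i=0$ and the Lipschitz operators $B_i=(\nabla_x\Phi_i,-\nabla_y\Phi_i)$.
\end{example}

\paragraph{Splitting algorithms on networks}
Arag\'on-Artacho, Malitsky, Tam and Torregrosa-Bel\'en \cite{AMTT} showed that \eqref{eq:problem} can be solved on a ring by a forward-backward method in which neighbours exchange a few vectors per iteration and no global sum is formed. Their method builds on \cite{Ryu,MT}, and there are now versions for other topologies \cite{DTT,XZ} and accelerated decentralised methods \cite{NNT}. The memory used by splitting operators of this type is known to be minimal \cite{MT,MBG}. What makes them attractive on a network, however, is their use of communication. It is therefore natural to ask how far this can be reduced. An agent may do much more than send combinations of operator values: it may compress its messages, or describe its operator through a sketch or a preconditioner.

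\paragraph{Known lower bounds}
There are two kinds of results. Those of the first kind capture the dependence on $\kappa$, but restrict the algorithm. Arjevani and Shamir \cite{AS} proved that $\Omega(\sqrt\kappa\log(1/\eps))$ rounds are needed under a span assumption on the iterates, and treated unrestricted algorithms in the case of a single round. Span assumptions also underlie the bounds for networks \cite{Scaman}, for decentralised variational inequalities \cite{Kovalev} and for compressed communication \cite{HHY}. The bounds in \cite{Woodworth,Zhou} instead charge for each access to the local data.

Results of the second kind apply to all protocols, and go back to Tsitsiklis and Luo \cite{TL}. They give $\Omega(d\log(1/\eps))$ bits for two parties, and a corresponding bound for many parties \cite{KA}, but do not grow polynomially with $\kappa$. Bounds quadratic in $d$ are known for linear systems and regression with unrestricted conditioning \cite{DKS,VWW}. To our knowledge, it has remained open whether the factor $\sqrt\kappa$ is a real cost of communication or an artefact of the span assumption, even for two quadratic functions.

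\paragraph{Our contribution}
We show that the cost is real. Set
\begin{equation}\label{eq:KM}
K:=\begin{cases}\sqrt\kappa&\text{in the cocoercive case},\\ \kappa&\text{in the Lipschitz case},\end{cases}
\qquad M:=K\log(1/\eps).
\end{equation}
Suppose that $K$ and $1/\eps$ exceed absolute constants and that $d\geq CM^{12}$ for an absolute constant $C$. Theorems~\ref{th:main} and~\ref{th:upper} give the following for every $n\geq2$.
\begin{itemize}
\item Every protocol transmits $\Omega(ndM)$ bits, however many rounds it uses.
\item Every protocol takes $\Omega(nM)$ rounds, unless it uses messages of $\Omega(d^2/(nM^{11}))$ bits.
\item When $A_i=0$, a single protocol achieves $O(nM)$ rounds and $O(ndM\log n)$ bits.
\end{itemize}
Thus, for two parties, the communication complexity is $\Theta(dM)$. No compression scheme can improve, by more than a constant factor, on sending one vector per iteration of an optimal method at a constant number of bits per coordinate.

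The main difficulty is that solutions are cheap to verify: a solution and the values of the $B_i$ there form a short certificate. So the proof has to follow the conversation as it unfolds. We encode in the solution the vectors $v_0,Uv_0,VUv_0,\dots$, where $U$ and $V$ are random orthogonal matrices held by distant agents. We then show that knowledge of this sequence advances by $O(1)$ terms for every $d$ bits sent.

This is a continuous analogue of pointer chasing \cite{NW,FM}, and we borrow from there the idea of conditioning on the earlier pointers. The greedy construction in Lemma~\ref{l:block} is inspired by the density-restoring partitions of \cite{GPW}. What is different here is that a vector can be partly known, and that information about it can be spread over many directions. The hard quadratics are randomly rotated relatives of the classical chain functions \cite{Nesterov}, placed on the network as in \cite{Scaman}.

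\bigskip
Section~\ref{s:prelim} fixes the model and proves an estimate for random orthogonal matrices. Section~\ref{s:products} contains the two-party argument, which Section~\ref{s:ring} transfers to rings. Section~\ref{s:upper} gives the matching method.

\section{Preliminaries}\label{s:prelim}
We write $P_S$ for the orthogonal projection onto a subspace $S$ and $J_B:=(\Id+B)^{-1}$ for the resolvent of $B$. All maps are assumed measurable, and $\log$ is the natural logarithm. An operator $B\colon\R^d\to\R^d$ is \emph{$\mu$-strongly monotone} if $\ip{Bx-By}{x-y}\geq\mu\|x-y\|^2$ for all $x,y$. It is \emph{$\frac1L$-cocoercive} if $\ip{Bx-By}{x-y}\geq\frac1L\|Bx-By\|^2$ for all $x,y$.

\begin{definition}\label{d:instance}
An \emph{instance} is a tuple $(B_1,\dots,B_n)$ of $\mu$-strongly monotone operators on $\R^d$ which are all $\frac1L$-cocoercive (the cocoercive case) or all $L$-Lipschitz (the Lipschitz case), and for which the zero $x^*$ of $\sum_iB_i$ satisfies
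\[
\|x^*\|\leq1\quad\text{and}\quad\|B_i(x^*)\|\leq\mu K\quad(i=1,\dots,n).
\]
\end{definition}
The last two conditions fix the scale of the primal and dual solutions.

\begin{definition}\label{d:protocol}
Agents $1,\dots,n$ are placed on a cycle, with two parallel links if $n=2$. Agent $i$ knows $B_i$. All agents know the parameters and share a random seed. A \emph{protocol} runs for a prescribed number of rounds. In each round, each agent sends a binary string along each of its links, and this string is an arbitrary function of what the agent knows. It must belong to a prefix-free set, possibly consisting of the empty string alone, which is determined by the round, the direction, the seed and the earlier traffic on that link. The protocol has \emph{accuracy} $\eps$ if, on every instance, Agent~$1$ outputs a point $\hat x$ with $\|\hat x-x^*\|\leq\eps$ with probability at least $2/3$. Its \emph{cost} is the largest total number of bits sent on an instance.
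\end{definition}
The prefix-free rule is the usual one. It prevents silence from carrying information free of charge.

We also use two kinds of deterministic protocols between Alice, who knows $U$, and Bob, who knows $V$. In an \emph{$\ell$-bit protocol}, they write $\ell$ bits one at a time. The earlier bits determine who writes next, and each bit is a function of the earlier bits and the writer's input. In a \emph{$\tau$-round protocol}, both players simultaneously write a string of prescribed length in each round, as a function of their own input and the earlier rounds. In both cases, any initial part of the transcript is a \emph{rectangle partition}, by which we mean a finitely-valued function of $(U,V)$ whose level sets are product sets. Conditioning on the value of a rectangle partition preserves the independence of $U$ and $V$.

A random orthogonal $p\times p$ matrix $U$ is \emph{uniform outside} a subspace $S$ if $U|_S$ is deterministic and $U|_{S^\perp}$ is a Haar-distributed isometry onto $(US)^\perp$. In that case, for any fixed $S'\supseteq S$, the matrix $U$ is uniform outside $S'$ conditionally on $U|_{S'}$. For subspaces $S,Y$ and a vector $u$, put
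\[
r(U,S,Y,u):=\|P_{Y'}UP_{S^\perp}u\|^2,\quad\text{where }Y':=P_{(US)^\perp}Y.
\]
Since $Y\subseteq US\oplus Y'$, we have
\begin{equation}\label{eq:pyth}
\|P_YUu\|^2\leq\|P_Su\|^2+r(U,S,Y,u).
\end{equation}

The proof of the next lemma combines two known devices: comparison with a Gaussian matrix \cite{MP} and Gaussian linearisation of a quadratic form \cite{HKZ}.

\begin{lemma}\label{l:mgf}
Let $U$ be uniform outside $S$, where $\dim S\leq p/2$. Let $\nu$ be a probability measure on pairs $(u,Y)$ with $\|u\|\leq1$ and $\dim Y\leq N$. Suppose that $\sigma>0$ and $\int\ip{u}{\xi}^2d\nu\leq\sigma$ for all unit vectors $\xi\in S^\perp$. Then $R(U):=\int r(U,S,Y,u)\,d\nu$ satisfies
\[
\E R(U)\leq\frac{2N}p\quad\text{and}\quad\E\exp\Bigl(\frac{pR(U)-12N}{24\sigma}\Bigr)\leq1.
\]
\end{lemma}
\begin{proof}
Let $k:=\dim S^\perp\geq p/2$. The first bound holds because $UP_{S^\perp}u$ is uniform on a sphere of radius at most $1$ in a space of dimension $k$.

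For the second, identify $U|_{S^\perp}$ with a Haar matrix $O$ of size $k$, and equip matrices with the Frobenius inner product. A standard Gaussian $k\times k$ matrix has polar decomposition $G=OP$, where $P$ is independent of $O$ and $\E P=\alpha\Id$. We have $\E\tr P^2=k^2$ and $\E\tr P^4=k^2(2k+1)\leq3k^3$. H\"older's inequality then gives $\E\tr P\geq\sqrt{k^3/3}$, so $\alpha^2\geq k/3\geq p/6$. Since $\E[G\mid O]=\alpha O$, Jensen's inequality yields
\begin{equation}\label{eq:subg}
\E e^{\ip ZO}\leq\E e^{\ip ZG/\alpha}\leq e^{3\|Z\|_F^2/p}\quad\text{for every matrix }Z.
\end{equation}
Now $R(U)=\ip O{\mathcal TO}$, where $\ip Z{\mathcal TZ}:=\int\|P_{Y'}ZP_{S^\perp}u\|^2d\nu$. This form is nonnegative, is at most $\sigma\|Z\|_F^2$, and has trace at most $N$. Let $t_i$ be the eigenvalues of $\mathcal T$, let $s:=p/(24\sigma)$, and let $G'$ be an independent standard Gaussian matrix. By \eqref{eq:subg},
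\[
\E e^{sR(U)}=\E e^{\sqrt{2s}\ip{\mathcal T^{1/2}G'}O}\leq\E e^{\ip{G'}{\mathcal TG'}/(4\sigma)}=\prod_i\Bigl(1-\frac{t_i}{2\sigma}\Bigr)^{-1/2}\leq e^{N/(2\sigma)}.
\]
The last step uses $(1-x)^{-1/2}\leq e^x$ on $[0,\frac12]$.
\end{proof}

\section{A Lower Bound for Alternating Matrix Products}\label{s:products}
Let $U$ and $V$ be independent Haar orthogonal $p\times p$ matrices, held by Alice and Bob respectively. Fix a unit vector $v_0\in\R^p$ and define
\[
v_{j+1}:=U_jv_j,\quad\text{where }U_j:=U\text{ for even }j\text{ and }U_j:=V\text{ for odd }j.
\]
We abbreviate $(v_0,\dots,v_{j-1})$ to $v_{<j}$. Throughout this section, $\eta\in(0,1)$ and
\begin{equation}\label{eq:params}
p\geq10^7\eta^{-6},\quad b:=10^{-7}\eta^5p^2,\quad N:=\Bigl\lfloor\frac{\eta^2p}{600}\Bigr\rfloor,\quad\theta:=\frac3{\eta N},\quad\Delta:=\Bigl\lfloor\frac p{96}\Bigr\rfloor.
\end{equation}
Then $N\geq\eta^2p/601\geq10^4\eta^{-4}$ and $\theta\leq1803/(\eta^3p)$, from which
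\begin{equation}\label{eq:small}
\frac\theta\eta+\frac{12N+24\theta b}p\leq\frac{\eta^2}{16}.
\end{equation}

For a positive semidefinite matrix $\Sigma$, let $\|\Sigma\|_{(N)}$ be the sum of its $N$ largest eigenvalues. This is the maximum of $\tr(P_Y\Sigma)$ over subspaces with $\dim Y\leq N$. For a rectangle partition $\Gamma$, we measure what is known about $v_j$ by
\[
\rho_j(\Gamma):=\E\|\Sigma_j(\Gamma)\|_{(N)},\quad\text{where }\Sigma_j(\Gamma):=\E\bigl[v_jv_j^T\mid v_{<j},\Gamma\bigr].
\]
Thus $\rho_j(\Gamma)\leq1$ is the largest expected squared length of the projection of $v_j$ onto an $N$-dimensional subspace chosen by an observer of $v_{<j}$ and $\Gamma$. The empty transcript is denoted by $\varnothing$, and we put
\[
S_j:=\spn\{v_i:0\leq i\leq j-2,\ i\equiv j \pmod 2\}.
\]

\begin{lemma}\label{l:basic}
Let $\Gamma$ be a rectangle partition. The following assertions hold.
\begin{enumerate}[(a)]
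\item Given $v_{<j}$, the matrices $U$ and $V$ are independent, and $U_j$ is uniform outside $S_j$. Given $(v_{<j},\Gamma)$, the vector $v_j$ is independent of $U_j$.
\item If a subspace $Y$ with $\dim Y\leq N$ is a function of $(v_{<j},\Gamma,U_j)$, then $\E\|P_Yv_j\|^2\leq\rho_j(\Gamma)$.
\item $\rho_j(\varnothing)\leq j\eta^2$ for all $j\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a): Reveal $v_1,v_2,\dots$ in turn. Revealing $v_{i+1}$ conditions only $U_i$, on its value at the already known vector $v_i$. By induction, the two matrices stay independent, and each is uniform outside the span of the vectors to which it has been applied. They remain independent given $\Gamma$. Finally, $v_0$ is deterministic, and for $j\geq1$ the vector $v_j$ is a function of $v_{j-1}$ and the matrix other than $U_j$.

(b): By (a), $\E\|P_Yv_j\|^2=\E\tr(P_Y\Sigma_j(\Gamma))$.

(c): We may assume $j\leq\eta^{-2}$, since otherwise the bound exceeds $1$. For $i<j$, apply \eqref{eq:pyth} with $S=S_i$, followed by the first bound in Lemma~\ref{l:mgf} conditionally on $v_{<i}$. This gives $\rho_{i+1}(\varnothing)\leq\E\|P_{S_i}v_i\|^2+2N/p$. The expectation is zero for $i=0$, and is at most $\rho_i(\varnothing)$ by (b). Since $2N/p\leq\eta^2$, the claim follows by induction.
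\end{proof}

The next three lemmas share the following notation. Fix $j\leq1/\eta$ and a rectangle partition $\Gamma$, and condition on $v_{<j}$. For each value $\pi$ of $\Gamma$ with positive conditional probability, let
\begin{itemize}
\item $\nu_\pi$ be the law of $v_j$ given $\Gamma=\pi$, and $\Sigma_\pi$ its matrix of second moments;
\item $E_\pi$ be the span of the eigenvectors of $\Sigma_\pi$ with eigenvalue at least $\theta$, so that $\dim E_\pi\leq1/\theta\leq N$;
\item $Y_\pi(v)$ be the span of $N$ leading eigenvectors of $\Sigma_{j+1}(\Gamma)$ when $\Gamma=\pi$ and $v_j=v$.
\end{itemize}
Given $v_{<j}$ and $\pi$, these objects are deterministic. With $Y:=Y_\Gamma(v_j)$ and $E:=E_\Gamma$, we have $\rho_{j+1}(\Gamma)=\E\|P_YU_jv_j\|^2$. We first show that only the component of $v_j$ in $E$ matters.

\begin{lemma}\label{l:light}
If $\Gamma$ takes at most $2^b$ values, then $\rho_{j+1}(\Gamma)\leq\E\|P_YU_jP_Ev_j\|^2+\eta/2$.
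\end{lemma}
\begin{proof}
Condition on $v_{<j}$ and put $c:=P_{E^\perp}v_j$. Given $\Gamma$, the matrix of second moments of $c$ is at most $\theta\Id$. Hence $\E\|P_{S_j}c\|^2\leq\theta j\leq\theta/\eta$. Define
\[
R_\pi(U_j):=\int r\bigl(U_j,S_j,Y_\pi(v),P_{E_\pi^\perp}v\bigr)\,d\nu_\pi(v).
\]
By Lemma~\ref{l:basic}(a), $\E\,r(U_j,S_j,Y,c)=\E R_\Gamma(U_j)$. For each fixed $\pi$, Lemma~\ref{l:mgf} applies to $R_\pi$ with $\sigma=\theta$; here we do not condition on $\Gamma=\pi$. By Jensen's inequality,
\[
\frac{p\,\E R_\Gamma(U_j)-12N}{24\theta}\leq\log\sum_\pi\E\exp\Bigl(\frac{pR_\pi(U_j)-12N}{24\theta}\Bigr)\leq b.
\]
Together with \eqref{eq:pyth} and \eqref{eq:small}, this gives $\E\|P_YU_jc\|^2\leq\eta^2/16$. It remains to note that $\|P_YU_jv_j\|^2-\|P_YU_jP_Ev_j\|^2\leq2\|P_YU_jc\|$, because both norms on the left are at most $1$.
\end{proof}

It follows that one round, even with very long messages, advances knowledge by one term.

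\begin{lemma}\label{l:round}
Consider a $\tau$-round protocol with at most $b$ bits in total, and let $\Pi_t$ be the transcript of its first $t$ rounds. For $t<\tau$ and $j\leq1/\eta$, we have $\rho_{j+1}(\Pi_{t+1})\leq\rho_j(\Pi_t)+\eta$.
\end{lemma}
\begin{proof}
Let $\Gamma$ consist of $\Pi_t$ and the message written in round $t+1$ by the holder of $U_j$. Passing from $\Gamma$ to $\Pi_{t+1}$ restricts only the other matrix, so $\rho_{j+1}(\Pi_{t+1})=\rho_{j+1}(\Gamma)$. Passing from $\Pi_t$ to $\Gamma$ restricts only $U_j$, so $\rho_j(\Gamma)=\rho_j(\Pi_t)$. By Lemmas~\ref{l:light} and~\ref{l:basic}(b),
\[
\rho_{j+1}(\Gamma)\leq\E\|P_Ev_j\|^2+\eta/2\leq\rho_j(\Gamma)+\eta/2.\qedhere
\]
\end{proof}

The following lemma is the key step. It treats a block of $\Delta$ bits, during which the players may alternate freely. The bits sent before the block may be far more numerous than $\Delta$. We confine their effect to a subspace which is chosen before the block begins.

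\begin{lemma}\label{l:block}
Consider a $\tau\Delta$-bit protocol with $1\leq\tau\leq1/\eta$, and let $\Pi_t$ be its first $t\Delta$ bits. For $t<\tau$ and $j\leq1/\eta$, we have
\[
\rho_{j+1}(\Pi_{t+1})\leq\tfrac12\rho_j(\Pi_t)+\tfrac12\rho_j(\Pi_{t+1})+\eta.
\]
\end{lemma}
\begin{proof}
Take $\Gamma=\Pi_{t+1}$. Since $\tau\Delta\leq p/\eta\leq b$, Lemma~\ref{l:light} applies. Condition on $v_{<j}$. For a value $\pi$ of $\Gamma$ and a subspace $S\supseteq S_j$ with $\dim S<N$, define
\[
\sigma_{\pi,S}:=\max_{\xi\in S^\perp,\ \|\xi\|=1}\ip\xi{\Sigma_\pi\xi},\qquad
R_{\pi,S}(U_j):=\int r\bigl(U_j,S,Y_\pi(v),P_{E_\pi}v\bigr)\,d\nu_\pi(v).
\]
Call $\pi$ \emph{exceptional for} $S$ if
\[
pR_{\pi,S}(U_j)>12N+48\Delta\sigma_{\pi,S}.
\]
For fixed $\pi$ and $S$, this event has two properties.
\begin{enumerate}[(i)]
\item It is determined by the restriction of $U_j$ to $S+E_\pi$, since this space contains both $S$ and $P_{S^\perp}P_{E_\pi}v$.
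\item Its probability given $U_j|_S$ is at most $e^{-2\Delta}$. Indeed, $P_{E_\pi}\Sigma_\pi P_{E_\pi}\preceq\Sigma_\pi$, so Lemma~\ref{l:mgf} applies with $\sigma=\sigma_{\pi,S}$ and we use Markov's inequality. If $\sigma_{\pi,S}=0$, then $R_{\pi,S}=0$ and the event is empty.
\end{enumerate}

We now build a subspace from $U_j$ and $\Pi_t$. Start with $S=S_j$. As long as some value $\pi$ extending $\Pi_t$ is exceptional for $S$, take the lexicographically first one and replace $S$ by $S+E_\pi$. If $\tau$ replacements are made, stop and declare failure. At all times,
\[
\dim S\leq j+\tau/\theta\leq1/\eta+N/3<N.
\]

To bound the probability of failure, fix a string of length $t\Delta$ and a sequence $\pi_1,\dots,\pi_\tau$ of extensions of it. The subspaces $S^{(i)}:=S_j+E_{\pi_1}+\dots+E_{\pi_i}$ are then deterministic. By (i) and (ii), the probability that $\pi_i$ is exceptional for $S^{(i-1)}$ for every $i$ is at most $e^{-2\tau\Delta}$. There are at most $2^{t\Delta+\tau\Delta}\leq2^{2\tau\Delta}$ such choices. Hence failure has probability at most $(2/e)^{2\tau\Delta}\leq e^{-\Delta/2}\leq\eta/4$.

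Let $S$ be the final subspace. If there is no failure, then the actual value $\pi=\Pi_{t+1}$ is not exceptional for $S$. Using \eqref{eq:pyth} and $48\Delta\leq p/2$, we obtain
\begin{align*}
\int\|P_{Y_\pi(v)}U_jP_{E_\pi}v\|^2d\nu_\pi(v)
&\leq\tr(P_S\Sigma_\pi)+\tfrac12\sigma_{\pi,S}+\frac{12N}p\\
&\leq\tfrac12\tr(P_S\Sigma_\pi)+\tfrac12\|\Sigma_\pi\|_{(N)}+\frac{12N}p.
\end{align*}
The second line holds because $\tr(P_S\Sigma_\pi)+\sigma_{\pi,S}=\tr(P_{S'}\Sigma_\pi)$ for a subspace $S'$ of dimension $\dim S+1\leq N$. In the case of failure, the left-hand side is at most $1$.

Now take expectations, including over $v_{<j}$. Since $v_j$ and $U_j$ are independent given $(v_{<j},\Gamma)$, we get
\[
\E\|P_YU_jP_Ev_j\|^2\leq\tfrac12\E\|P_Sv_j\|^2+\tfrac12\rho_j(\Pi_{t+1})+\frac{12N}p+\frac\eta4.
\]
The subspace $S$ is a function of $(v_{<j},\Pi_t,U_j)$ alone. Therefore Lemma~\ref{l:basic}(b), applied to the \emph{earlier} transcript, gives $\E\|P_Sv_j\|^2\leq\rho_j(\Pi_t)$. As $12N/p\leq\eta/4$, Lemma~\ref{l:light} completes the proof.
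\end{proof}

We can now state the main result of this section.

\begin{theorem}\label{th:products}
Assume \eqref{eq:params}. The following assertions hold.
\begin{enumerate}[(a)]
\item If $\Pi$ is the transcript of a $\tau\Delta$-bit protocol with $1\leq\tau\leq1/\eta$, then $\rho_j(\Pi)\leq2^\tau(3/4)^j+j\eta$ for all $j\geq0$.
\item If $\Pi$ is the transcript of a $\tau$-round protocol with at most $b$ bits in total, then $\rho_j(\Pi)\leq j\eta$ for all $j>\tau$.
\end{enumerate}
\end{theorem}
\begin{proof}
Both bounds are trivial for $j>1/\eta$.

(a): We show that $\rho_j(\Pi_t)\leq2^t(3/4)^j+j\eta$ for all $t\leq\tau$, by induction on $j$. The case $j=0$ is clear, and the case $t=0$ is Lemma~\ref{l:basic}(c). The inductive step follows from Lemma~\ref{l:block} and the identity $\frac12(2^t+2^{t+1})=\frac34\,2^{t+1}$.

(b): Applying Lemma~\ref{l:round} $\tau$ times gives $\rho_j(\Pi)\leq\rho_{j-\tau}(\varnothing)+\tau\eta$. Now use Lemma~\ref{l:basic}(c).
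\end{proof}

\section{Lower Bounds for Ring Networks}\label{s:ring}
In this section, $n\geq2$, $K\geq200$ and $0<\eps\leq1/1600$. After rescaling the operators, we may assume $\mu=1$. We put
\[
p:=\lfloor d/2\rfloor,\qquad\eta:=\frac1{100M^2},
\]
and assume that $p\geq10^7\eta^{-6}=10^{19}M^{12}$. The construction takes place in $\R^p\times\R^p$. If $d$ is odd, every operator acts as the identity on the spare coordinate.

Let $m:=\lceil n/4\rceil$, so that $2\leq n/m\leq4$, and consider the two arcs
\[
I_1:=\{1,\dots,m\},\qquad I_2:=\{\lfloor n/2\rfloor+1,\dots,\lfloor n/2\rfloor+m\}.
\]
Each of the two paths joining them has at least $D:=\lfloor n/2\rfloor+1-m\geq n/8$ links. With $U,V$ and $v_j$ as in Section~\ref{s:products}, define
\[
W:=\begin{pmatrix}0&V\\U&0\end{pmatrix},\qquad e_j:=W^j\binom{v_0}0.
\]
The matrix $W$ is orthogonal, and $e_j$ equals $(v_j,0)$ for even $j$ and $(0,v_j)$ for odd $j$. Our operators are
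\begin{equation}\label{eq:hard}
B_i(z):=\begin{cases}z+aH_Uz&\text{if }i\in I_1,\\ z+aH_Vz-g&\text{if }i\in I_2,\\ z&\text{otherwise}.\end{cases}
\end{equation}
In the cocoercive case, we take $a:=(K^2-1)/2$, let $h>1$ solve $h(h-1)=ma/n$, and set
\[
H_U:=\begin{pmatrix}\Id&-U^T\\-U&\Id\end{pmatrix},\qquad H_V:=\begin{pmatrix}\Id&-V\\-V^T&\Id\end{pmatrix}.
\]
In the Lipschitz case, we take $a:=(K-1)/3$ and $h:=1+2ma/n$, and set
\[
H_U:=\begin{pmatrix}\Id&0\\-2U&\Id\end{pmatrix},\qquad H_V:=\begin{pmatrix}\Id&-2V\\0&\Id\end{pmatrix}.
\]
In both cases, $K/6\leq h\leq K/2+1$. Finally, put $q:=1-1/h$ and
\begin{equation}\label{eq:u}
u:=\sqrt{1-q^2}\,(\Id-qW)^{-1}e_0=\sqrt{1-q^2}\sum_{j\geq0}q^je_j,
\end{equation}
and choose $g$ so that the zero of $\sum_iB_i$ is $x^*:=u/10$.

\begin{lemma}\label{l:instance}
The operators in $I_1$ depend only on $U$, and those in $I_2$ only on $V$. With probability at least $9/10$, we have $\frac12\leq\|u\|\leq2$, and in that event \eqref{eq:hard} is an instance in the sense of Definition~\ref{d:instance}.
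\end{lemma}
\begin{proof}
In the cocoercive case, $H_U$ and $H_V$ are symmetric with spectrum $\{0,2\}$. Hence each $B_i$ is the gradient of a quadratic function whose Hessian has spectrum in $[1,K^2]=[\mu,L]$. Since $n/(ma)=(1-q)^2/q$, the linear part of $\sum_iB_i$ is
\[
n\Id+ma(2\Id-W-W^T)=\frac{ma}q(\Id-qW)^T(\Id-qW).
\]
So $g$ is a deterministic multiple of $(\Id-qW^T)e_0=(v_0,-qV^Tv_0)$, which depends only on $V$.

In the Lipschitz case, $H_U$ and $H_V$ are monotone with norm at most $3$. Hence each $B_i$ is $1$-strongly monotone and $K$-Lipschitz. The linear part of $\sum_iB_i$ is $(n+2ma)(\Id-qW)$, so $g$ is a deterministic multiple of $e_0$.

As $\ip{e_i}{e_{i+k}}=\ip{e_0}{e_k}$, we have $\|u\|^2=1+2\sum_{k\geq1}q^k\ip{e_0}{e_k}$. By Lemma~\ref{l:basic}(b) and (c), $\E|\ip{e_0}{e_k}|\leq\eta\sqrt k$. Therefore $\E\bigl|\|u\|^2-1\bigr|\leq2\eta h^2\leq1/50$, and Markov's inequality gives the stated probability.

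Suppose that $\|u\|\leq2$, so that $\|x^*\|\leq1/5$. We claim that $\|B_i(x^*)\|\leq(3K+1)\|x^*\|$ for $i\in I_1$. In the Lipschitz case, this is immediate. In the cocoercive case, $x^*=(x,w)$ satisfies $w=qUx$ by \eqref{eq:u}. Since $a\leq4h^2$, this gives
\[
a\|H_Ux^*\|=\sqrt2\,a\|x\|/h\leq4\sqrt2\,h\|x^*\|\leq3K\|x^*\|.
\]
For $i\in I_2$, the identity $\sum_kB_k(x^*)=0$ and the bound $n-2m\leq2m$ then give $\|B_i(x^*)\|\leq(3K+3)\|x^*\|$. Thus $\|B_i(x^*)\|\leq K$ for all $i$.
\end{proof}

Let $J$ be the largest even integer with $q^J\geq40\eps$. We have $1/h\leq\log(1/q)\leq2/h$ and $\log\frac1{40\eps}\geq\frac12\log\frac1\eps$. Since $M\geq1400$, it follows that
\begin{equation}\label{eq:J}
50\leq M/25\leq M/24-2\leq J\leq M.
\end{equation}
The next lemma shows that an accurate output would reveal too much about $v_J,v_{J+1},\dots$.

\begin{lemma}\label{l:fail}
Let $\Pi$ be the transcript of either a $\lfloor J/5\rfloor\Delta$-bit protocol, or a $(J-1)$-round protocol with at most $b$ bits in total. Let $\hat x$ be any function of $U$ and $\Pi$. Then the event that $\|u\|\geq\frac12$ and $\|\hat x-x^*\|\leq\eps$ has probability less than $\frac12$.
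\end{lemma}
\begin{proof}
Since $2^{1/5}\cdot\frac34\leq\frac78$, Theorem~\ref{th:products} gives, in both cases,
\begin{equation}\label{eq:rho}
\rho_k(\Pi)\leq(7/8)^k+k\eta\qquad\text{for all }k\geq J.
\end{equation}
Write $u=u_0+q^JW^Ju$, where $u_0:=\sqrt{1-q^2}\sum_{k<J}q^ke_k$. Let $y=(y',y'')$ be the unit vector in the direction of $10\hat x-u_0$, or zero if this vector vanishes. Then $y$ is a function of $(v_{<J},\Pi,U)$. On the event in the statement,
\[
\|q^{-J}(10\hat x-u_0)-W^Ju\|\leq10\eps q^{-J}\leq\tfrac14\quad\text{and}\quad\|W^Ju\|\geq\tfrac12,
\]
and so $\ip y{W^Ju}^2\geq\frac14-\frac1{16}=\frac3{16}$.

On the other hand, let $k\geq J$ be even. Then $U_k=U$, and
\[
\ip y{e_k}=\ip{y'}{v_k},\qquad\ip y{e_{k+1}}=\ip{U^Ty''}{v_k}.
\]
By Lemma~\ref{l:basic}(b), both quantities have second moment at most $\rho_k(\Pi)$. Using the Cauchy--Schwarz inequality, $(1-q^2)h\leq2$, \eqref{eq:rho} and \eqref{eq:J}, we obtain
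\[
\E\ip y{W^Ju}^2\leq2\sum_{i\geq0}q^i\,\E\ip y{e_{J+i}}^2\leq18(7/8)^J+2\eta h(J+h)\leq0.07.
\]
By Markov's inequality, the event has probability at most $0.07\cdot\frac{16}3<\frac12$.
\end{proof}

We are now ready for the main result of the paper.

\begin{theorem}\label{th:main}
There are absolute constants $c,C>0$ with the following property. Let $n\geq2$, $K\geq200$, $0<\eps\leq1/1600$ and $d\geq CM^{12}$, with $K$ and $M$ given by \eqref{eq:KM}. In both the cocoercive and the Lipschitz case, every protocol with accuracy $\eps$ satisfies the following.
\begin{enumerate}[(a)]
\item Its cost is at least $c\,ndM$ bits.
\item If each of its messages has at most $c\,d^2/(nM^{11})$ bits, then it has at least $c\,nM$ rounds.
\end{enumerate}
This remains true if the protocol only has to handle affine operators and, in the cocoercive case, only gradients of quadratic functions.
\end{theorem}
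\begin{proof}
Run the protocol on the random operators \eqref{eq:hard}.

(a): Let $\mathcal C$ be the cost. For $s=1,\dots,D$, the $s$th links of the two paths from $I_1$ to $I_2$ form a cut separating the arcs. These $D$ cuts are pairwise disjoint. In any execution on an instance, at most a fraction $1/20$ of them carry more than $20\mathcal C/D$ bits. By Lemma~\ref{l:instance} and averaging, we can fix a seed and a cut such that, with probability at least $\frac9{10}(\frac23-\frac1{20})>\frac12$ over $(U,V)$, we have $\|u\|\geq\frac12$, the output is accurate, and the cut carries at most $20\mathcal C/D$ bits.

Let Alice simulate the side of the cut containing $I_1$, and Bob the other side. In each round, they write the messages crossing the cut in a fixed order. By the prefix-free rule, the earlier bits determine who writes next. Truncate or pad this transcript to $\lfloor J/5\rfloor\Delta$ bits. If $20\mathcal C/D\leq\lfloor J/5\rfloor\Delta$, then on the event above Alice can compute the output of Agent~$1$ from $U$ and the transcript. This contradicts Lemma~\ref{l:fail}. Hence
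\[
\mathcal C>\frac D{20}\lfloor J/5\rfloor\Delta\geq c\,ndM.
\]

(b): Suppose that there are at most $(J-1)D$ rounds, and that messages have at most $\beta\leq cd^2/(nM^{11})$ bits. Fix a seed for which $\|u\|\geq\frac12$ and the output is accurate with probability at least $\frac9{10}\cdot\frac23>\frac12$. Group the rounds into $J-1$ phases of $D$ rounds each. In each phase, Alice writes all messages which leave $I_1$ during that phase, and Bob writes all those which leave $I_2$.

The agents outside the two arcs have no private input. Moreover, a message leaving one arc in round $s$ cannot affect what the other arc sends before round $s+D$. Hence each player's string is a function of that player's matrix and the earlier phases. The output of Agent~$1$ is a function of $U$ and the whole transcript. Encoding each message with exactly $2\beta$ bits, we obtain a $(J-1)$-round protocol with at most $8JD\beta\leq8Mn\beta$ bits. For small enough $c$, this is at most $b=10^{-17}p^2/M^{10}$, which contradicts Lemma~\ref{l:fail}. So there are more than $(J-1)D\geq c\,nM$ rounds.
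\end{proof}

\begin{remark}[Without strong monotonicity]
Suppose that $\mu$ is not given, that a solution of norm at most $1$ exists, and that the goal is $\|\frac1n\sum_iB_i(\hat x)\|\leq\delta$. On instances with $\mu=1600\delta$, such a point is within $1/1600$ of $x^*$. So, if $L/\delta$ is large and $d$ exceeds a polynomial in $L/\delta$, Theorem~\ref{th:main} gives a lower bound of $\Omega(nd\sqrt{L/\delta})$ bits for cocoercive operators and $\Omega(ndL/\delta)$ bits for monotone Lipschitz operators.
\end{remark}

\begin{remark}[Saddle-point problems]
Write the operators of the Lipschitz case as $B_i(x)=(Q_i+\Omega_i)x-g_i$, with $Q_i$ symmetric and $\Omega_i$ skew-symmetric, and put
\[
\Phi_i(x,y):=\tfrac12\ip x{Q_ix}+\ip x{\Omega_iy}-\tfrac12\ip y{Q_iy}-\tfrac1{\sqrt2}\ip{g_i}{x-y}.
\]
In the orthogonal coordinates $(x\pm y)/\sqrt2$, the operator $(\nabla_x\Phi_i,-\nabla_y\Phi_i)$ is the direct sum of $B_i$ and $Q_i-\Omega_i$. The bounds with $K=\kappa$ therefore hold for Example~\ref{ex:saddle}, even with quadratic $\Phi_i$.
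\end{remark}

\section{A Quantised Peaceman--Rachford Method}\label{s:upper}
To match the lower bounds, we combine two known ingredients: the relaxed Peaceman--Rachford method in the product space \cite{LM}, and unbiased random rounding \cite{QSGD}. The point to check is that the number of bits per coordinate need not grow with $\kappa$. For $\bz=(z_1,\dots,z_n)\in(\R^d)^n$, write $\bar z:=\frac1n\sum_iz_i$. With $\lambda:=1/(\mu K)$, define
\[
T(\bz)_i:=(2J_{\lambda B_i}-\Id)(2\bar z-z_i),\qquad F:=\Id-T.
\]

\begin{framed}
\noindent Start from $\bz^0=0$, and put $s_0:=\eps/\sqrt{Kd}$. In iteration $k$, every agent knows $\bar z^k$, and Agent $i$ knows $z_i^k$ and computes $F(\bz^k)_i$.
\begin{enumerate}
\item The agents find the least integer $\ell\geq0$ such that $s:=2^\ell s_0$ satisfies $\max_i\|F(\bz^k)_i\|\leq s\sqrt{nd}$.
\item Agent $i$ rounds each coordinate of $F(\bz^k)_i$ to one of the two nearest multiples of $s$, independently and without bias. It calls the result $y_i^k$ and sets $z_i^{k+1}:=z_i^k-\frac12y_i^k$.
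\item The integer vectors $y_i^k/s$ are added exactly along the ring and the sum is sent back, so that every agent obtains $\bar z^{k+1}$.
\end{enumerate}
\end{framed}

The contraction property below is standard; see \cite{Giselsson} for sharp constants.

\begin{lemma}\label{l:contraction}
For every instance, the point given by $z_i^*:=x^*-\lambda B_i(x^*)$ satisfies $T\bz^*=\bz^*$, $\bar z^*=x^*$ and $\|\bz^*\|^2\leq2n$. Moreover, $\|T\bz-\bz^*\|^2\leq(1-1/K)\|\bz-\bz^*\|^2$ for all $\bz$.
\end{lemma}
\begin{proof}
The first assertions follow from $\sum_iB_i(x^*)=0$ and Definition~\ref{d:instance}. Let $\xi:=x-x'$ and $\zeta:=B_i(x)-B_i(x')$. In both cases,
\[
\ip\xi\zeta\geq\tfrac\mu2\bigl(\|\xi\|^2+\lambda^2\|\zeta\|^2\bigr)\geq\tfrac\mu4\|\xi+\lambda\zeta\|^2.
\]
Hence $\|\xi-\lambda\zeta\|^2\leq(1-1/K)\|\xi+\lambda\zeta\|^2$, so $2J_{\lambda B_i}-\Id$ is $\sqrt{1-1/K}$-Lipschitz. Finally, the map $\bz\mapsto(2\bar z-z_i)_i$ is an isometry.
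\end{proof}

\begin{theorem}\label{th:upper}
Let $n\geq2$, $K\geq1$, $0<\eps\leq\frac12$ and $d\geq M$. After $k:=\lceil2K\log(10/\eps^2)\rceil$ iterations, $\|\bar z^k-x^*\|\leq\eps$ with probability at least $2/3$. The resulting protocol has $O(nM)$ rounds, messages of $O(d\log n)$ bits, and cost $O(ndM\log n)$, with absolute implied constants.
\end{theorem}
\begin{proof}
Write $F^t:=F(\bz^t)$ and $\delta_t:=\|\bz^t-\bz^*\|$. By Lemma~\ref{l:contraction},
\[
2\ip{F^t}{\bz^t-\bz^*}=\|F^t\|^2+\delta_t^2-\|T\bz^t-\bz^*\|^2\geq\|F^t\|^2+\delta_t^2/K.
\]
The total variance of the rounding is at most $nds^2/4$. By minimality of $\ell$, this is at most $\|F^t\|^2+nds_0^2/4$. Therefore
\[
\E[\delta_{t+1}^2\mid\bz^t]\leq\delta_t^2-\ip{F^t}{\bz^t-\bz^*}+\tfrac12\|F^t\|^2+\frac{nds_0^2}{16}\leq\Bigl(1-\frac1{2K}\Bigr)\delta_t^2+\frac{n\eps^2}{16K}.
\]
It follows that $\E\|\bar z^k-x^*\|^2\leq\E\delta_k^2/n\leq2e^{-k/(2K)}+\eps^2/8<\eps^2/3$. Markov's inequality gives the first claim.

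Each iteration needs four sweeps along the path $1,\dots,n$: two for $\ell$ and two for the sum. This takes $4(n-1)$ rounds, with one message in each. Every vector $y_i^t/s$ has $\ell_1$-norm at most $d\sqrt n+d$, so every partial sum has $\ell_1$-norm at most $\Lambda:=\lceil2n^{3/2}d\rceil$. There are at most $2^d\binom{\Lambda+d}d$ such integer vectors, so a code of fixed length $O(d\log n)$ suffices.

It remains to encode $\ell$. We have $\|F^t\|\leq2\delta_t$, and the rounding error has norm at most $s\sqrt{nd}\leq2\|F^t\|+\sqrt n$. Hence $\delta_{t+1}\leq4\delta_t+\sqrt n/2$, and so $\delta_t\leq2\sqrt n\,5^t$ for every outcome. Consequently $2^\ell\leq8\cdot5^t\sqrt K/\eps$. Thus $\ell=O(M)$, and $O(d)$ bits are enough.
\end{proof}

\begin{remark}[What remains open]
Theorems~\ref{th:main} and~\ref{th:upper} leave a factor $\log n$ in the number of bits, and we do not know whether it is needed. We have not optimised the exponent in $d\geq CM^{12}$. For affine operators, some such condition is necessary, because an agent can describe its whole operator with $d^2$ numbers. It would be interesting to know whether the lower bound persists until $M$ is nearly of order $d$.
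\end{remark}

\end{document}
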